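\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\htop}{h_{top}}

\title[The Minimal Entropy of a Mapping Class]{The Minimal Entropy of a Mapping Class on $G_2$-Manifolds and in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

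\begin{abstract}
In this paper, we show that Yomdin's homological bound is the infimum of topological entropy in every mapping class of every closed simply connected manifold of dimension at least 5. This answers a question of Shub in all dimensions other than 4. With the homology of the universal cover, the same holds for finite fundamental groups in dimension at least 6, and hence for every closed irreducible $G_2$-manifold. Moreover, when the manifold is simply connected and the bound is positive, we determine exactly which mapping classes contain a structurally stable diffeomorphism achieving it. Neither result requires passing to an iterate.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected smooth $n$-manifold with finite fundamental group, and let $\tilde M$ be its universal cover. For a diffeomorphism $f$ of $M$, let $\rho(f)$ be the spectral radius of a lift of $f$ acting on $H_*(\tilde M;\R)$. The choice of lift does not matter, since the powers of two lifts differ by one of finitely many deck transformations. Topological entropy is unchanged in a finite cover, so Yomdin's theorem \cite{Yomdin} gives
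\begin{equation}\label{yomdin}
\htop(g)\geq\log\rho(f)\quad\text{for every diffeomorphism $g$ homotopic to $f$.}
\end{equation}

A \emph{Smale diffeomorphism} is a structurally stable diffeomorphism whose nonwandering set is zero-dimensional. In 1975, Shub and Sullivan asked when a mapping class contains a diffeomorphism achieving the homological bound \cite[\S4]{SS}. In his ICM address, Shub asked whether, on a simply connected manifold, the bound can at least always be approached by structurally stable diffeomorphisms \cite[\S4.2, Problem 11]{Shub}. Our first theorem says that it can:

\begin{theorem}\label{main}
Suppose that $M$ is simply connected and $n\geq5$, or that $\pi_1(M)$ is finite and $n\geq 6$. For every diffeomorphism $f$ of $M$ and every $\varepsilon>0$, there is a Smale diffeomorphism $g$ isotopic to $f$ with $\htop(g)<\log\rho(f)+\varepsilon$. Consequently,
$$\inf\{\htop(g): g\text{ isotopic to }f\}=\log\rho(f).$$
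\end{theorem}

In dimensions 2 and 3 the only closed simply connected manifolds are spheres, whose mapping classes are represented by isometries and contain Morse--Smale diffeomorphisms. So only dimension 4 of Shub's question remains.

Our second theorem decides when a structurally stable diffeomorphism achieves the infimum. Let $M$ be simply connected and $\rho=\rho(f)>1$. For $|\zeta|=1$, put
$$\nu_f(\zeta)=\sum_k(-1)^k\,\big(\text{algebraic multiplicity of $\rho\zeta$ as an eigenvalue on }H_k(M;\C)\big).$$
A \emph{Perron number} is a real algebraic integer that exceeds the modulus of each of its other conjugates. If every eigenvalue of modulus $\rho$ is $\rho$ times a root of unity, then some power of $\rho$ is a Perron number. We write $p$ for the least exponent such that $\rho^p$ is Perron.

\begin{theorem}\label{exact}
Suppose that $M$ is simply connected, $n\geq5$, and $\rho=\rho(f)>1$. The following are equivalent:
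\begin{enumerate}
\item $f$ is isotopic to a Smale diffeomorphism with entropy $\log\rho$.
\item $f$ is homotopic to an Axiom A diffeomorphism with no cycles and entropy $\log\rho$.
\item Every eigenvalue of $f$ on $H_*(M;\C)$ of modulus $\rho$ is $\rho$ times a root of unity, and for roots of unity $\zeta$ the number $\nu_f(\zeta)$ depends only on the order of $\zeta^p$.
\end{enumerate}
\end{theorem}

Structurally stable diffeomorphisms satisfy Axiom A and have no cycles \cite{Mane}. Hence (1) implies (2), and the two theorems together show that a mapping class violating (3) contains no structurally stable entropy minimizer. We do not decide whether such a class can contain a non-hyperbolic minimizer.

\begin{remark}
All diffeomorphisms and isotopies below are $C^\infty$.
\end{remark}

\subsection{Context}

These results belong to two lines of work, which we describe in turn.

\subsubsection{Dynamical Systems}
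Shub and Sullivan reduced the construction of Smale diffeomorphisms on simply connected manifolds of dimension at least 6 to a problem about integer matrices \cite{SS}. Maller developed their theory in the presence of a fundamental group \cite{Maller}. When $\rho(f)=1$, there is a $K$-theoretic obstruction to finding a Morse--Smale representative \cite{SS,FS}; Theorem \ref{main} shows that this obstruction costs arbitrarily little entropy. Fried found minimizers in every mapping class of $S^3\times S^3$ \cite{Fried}. In dimension 4, minimizers were constructed by Farb--Looijenga on K3 surfaces \cite{FL} and by Wang--Wilkinson on K3 and rational surfaces \cite{WW3,WW2}.

The closest earlier work is that of Wang and Wilkinson \cite{WW}, for simply connected manifolds of dimension at least 6 and $\rho(f)>1$. They show that $f^k$ has a Smale representative whose entropy exceeds $\log\rho(f^k)$ by a bounded amount, which tends to zero along a subsequence. They also show that \emph{some power} of $f$ has a Smale representative achieving the bound if and only if the first half of condition (3) holds. For $f$ itself, they achieve the bound when one real eigenvalue dominates the rest of the action by a large factor.

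The difficulty in removing the iterate is as follows. The cancellations in a high power $A^q$ of an integer matrix can be exploited by passing to $q$ cyclically permuted copies of the generators. But the relations among these copies grow too fast, and a manifold does not have enough dimensions to keep resolving them. Our main new step, Lemma \ref{factor}, ends this process at once: we contract $I-zA$ to the identity through invertible \emph{real} power series, and then round the contraction to a product of integral polynomials. Representing matrices by polynomials and correcting low-order terms by extra factors are techniques from the inverse spectral problem for nonnegative matrices \cite{BH,KOR}. Approximating real power series by integral ones is familiar from \cite{Harbater}.

\subsubsection{$G_2$-Manifolds}
Our starting point was Thakar's construction of entropy minimizers in infinitely many mapping classes of one Joyce manifold \cite{Thakar}. Thakar also points out that no $G_2$ counterpart is known for the automorphisms of a K\"ahler manifold, whose entropy is always given by their action on homology. At the level of mapping classes, this formula holds on every closed irreducible $G_2$-manifold, that is, every closed 7-manifold with holonomy exactly $G_2$:

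\begin{corollary}\label{G2}
Let $f$ be a diffeomorphism of a closed irreducible $G_2$-manifold $M$. The infimum of entropy in its mapping class is $\log\rho(f)$. If $M$ is simply connected, $\rho(f)>1$, and the eigenvalues of modulus $\rho(f)$ are real, then a Smale diffeomorphism achieves the infimum.
\end{corollary}

\begin{proof}
The group $\pi_1(M)$ is finite \cite[Proposition 10.2.2]{Joyce}, so Theorem \ref{main} applies. Under the extra hypotheses, one of $\pm\rho$ is an eigenvalue, and the conjugates of $\rho$ of modulus $\rho$ are among $\pm\rho$. If $-\rho$ is not conjugate to $\rho$, then $p=1$. Otherwise $p=2$ and $\nu_f(1)=\nu_f(-1)$. Since $\nu_f$ is supported on $\pm1$, condition (3) holds in both cases.
\end{proof}

\subsection{Outline of the paper}
Section 2 reduces the construction of Smale diffeomorphisms to algebra, in the generality that we need. Section 3 contains the rounding argument and proves Theorem \ref{main}. Section 4 proves Theorem \ref{exact}. In Section 5, we give a mapping class of a $G_2$-manifold with no structurally stable minimizer, and list some questions.

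\section{The Shub--Sullivan Construction}

For simply connected manifolds of dimension at least 6, the result of this section is due to Shub and Sullivan \cite{SS}; see also \cite[Theorem 2.3]{WW}. We follow their method, adding what is needed for dimension 5 and for finite fundamental groups.

\subsection{Lattices}
Fix a finite group $\pi$ and an automorphism $\phi$ of $\pi$. Let $\Lambda=\Z\pi$, and let $R$ be the twisted polynomial ring $\Lambda[t]$ in which $t\lambda=\phi(\lambda)t$. For simply connected manifolds, $R=\Z[t]$.

By a \emph{module} we mean a left $R$-module $H$ that is finitely generated as an abelian group. We write $\spr H$ for the spectral radius of $t$ on $H\otimes\C$. A \emph{lattice} is a module that is free over $\Lambda$. A basis of a lattice gives a matrix $A$ over $\Lambda$ by $te_i=\sum_jA_{ij}e_j$. Let $|A|$ be the nonnegative integer matrix of $\ell^1$-norms of the entries of $A$. We call the lattice \emph{$r$-good} if $\spr|A|\leq r$ for some basis. We will use three facts:
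\begin{itemize}
\item An $r$-good lattice $L$ has $\spr L\leq r$.
\item An extension of one $r$-good lattice by another is $r$-good, since its matrix is block triangular.
\item The dual $\Hom_\Z(L,\Z)$, with the transpose of $t$, is a lattice for $\phi^{-1}$. Its matrix of norms is the transpose of $|A|$, so duality preserves goodness.
\end{itemize}

A \emph{complex} is a bounded chain complex of lattices with $R$-linear differentials. Two complexes are \emph{equivalent} if there is a $\Lambda$-linear chain homotopy equivalence between them that commutes with $t$ up to a $\phi$-semilinear chain homotopy.

\begin{lemma}\label{cyclic}
Let $r>1$ and let $H$ be a module with $\spr H<r$. There are generators $y_1,\dots,y_d$ of the abelian group $H$, an integer $q\geq1$, and integers $c_{ab}$ such that
$$t^qy_a=\sum_bc_{ab}y_b,\qquad \sum_b|c_{ab}|<r^q.$$
In particular, $H$ is a quotient of an $r'$-good lattice for some $r'<r$.
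\end{lemma}

\begin{proof}
Take all the torsion elements together with lifts of a basis of $H/\mathrm{torsion}$, and take $q$ large. For the last statement, use the lattice with basis $y_{a,j}$, $0\leq j<q$, in which $ty_{a,j}=y_{a,j+1}$ for $j<q-1$ and $ty_{a,q-1}=\sum_bc_{ab}y_{b,0}$. It maps onto $H$ by $y_{a,j}\mapsto t^jy_a$.
\end{proof}

\subsection{Fitting}
Let $M_0\subset\dots\subset M_n=M$ be a handle filtration, with $M_k$ obtained from $M_{k-1}$ by attaching $k$-handles. A diffeomorphism $g$ \emph{respects} it if $g(M_k)\subset\Int M_k$ for all $k<n$ and the images of the $k$-dimensional cores are transverse to the cocores of the $k$-handles. The \emph{geometric matrix} $G_k$ counts these intersection points without signs. We use the same words for a handlebody inside $M$.

\begin{theorem}[{\cite[\S1]{SS}}]\label{fitting}
If $g$ respects a handle filtration of $M$, then $g$ is isotopic to a Smale diffeomorphism with entropy $\log\max_k\spr G_k$.
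\end{theorem}

\subsection{The ends}
From now on $M$ is as in Theorem \ref{main} and $\pi=\pi_1(M)$. We say that disjoint $n$-dimensional handlebodies $N,N'\subset M$ are \emph{ends} for $f$ if:
\begin{itemize}
\item they have handles of index at most 2, and are balls if $n=5$;
\item their inclusions into $M$ induce isomorphisms on $\pi_1$;
\item $f$ respects the filtration of $N$, and $f^{-1}$ respects that of $N'$.
\end{itemize}
If $M$ is simply connected, then after an isotopy of $f$ any two disjoint balls are ends, with geometric matrices $(1)$. In general we have:

\begin{lemma}\label{ends}
Let $n\geq6$ and $r>\rho(f)$. After an isotopy, $f$ has ends whose geometric matrices all have spectral radius less than $r$.
\end{lemma}

\begin{proof}
Isotope $f$ so that it fixes a base point and maps a ball $N_0$ around that point into its interior. Let $\phi$ be the induced automorphism of $\pi$. Form $N_1\subset M$ by attaching a 1-handle $x_\gamma$ representing $\gamma$ for each $\gamma\in\pi$. Homotopic arcs are isotopic, so we may arrange that $f(N_1)\subset\Int N_1$ and that the image of the core of $x_\gamma$ crosses $x_{\phi(\gamma)}$ once and crosses no other handle. Then $G_1$ is a permutation matrix.

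Apply Lemma \ref{cyclic} to $\pi_2(M)=H_2(\tilde M)$, with $t=f_*$. By general position, we can form $N\subset M$ by attaching to $N_1$ disjoint 2-handles of two kinds:
\begin{itemize}
\item a handle $e_{\gamma,\delta}$ along the loop $x_\gamma x_\delta x_{\gamma\delta}^{-1}$, for each $\gamma,\delta\in\pi$;
\item a handle $y_{a,j}$, for each $a$ and $0\leq j<q$, attached along a small circle in $\partial N_0$, whose core capped off in $N_0$ represents $f_*^jy_a$.
\end{itemize}
Then $\pi_1(N)=\pi$.

The image of the core of $y_{a,j}$ is homotopic, relative to its boundary, to a disc in $\Int N$ that crosses only $y_{a,j+1}$, once, if $j<q-1$. If $j=q-1$, it is homotopic to a disc that crosses each $y_{b,0}$ exactly $|c_{ab}|$ times and crosses no other 2-handle. The image of the attaching circle of $e_{\gamma,\delta}$ is homotopic in $N_1$ to that of $e_{\phi(\gamma),\phi(\delta)}$. The two cores then differ by an element of $\pi_2(M)$, which is an integral combination of the $y_b$. So the image of the core of $e_{\gamma,\delta}$ is homotopic to a disc that crosses $e_{\phi(\gamma),\phi(\delta)}$ once and otherwise crosses only 2-handles of the form $y_{b,0}$.

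Since $f(N_1)$ is a neighborhood of a graph, these homotopies can be pushed off $\Int f(N_1)$. Since $n\geq6$, generic homotopies of 2-discs are isotopies. Extend them to an ambient isotopy and shrink the handles toward their cores. Now $f$ respects the filtration of $N$. The matrix $G_2$ is block triangular, with a permutation block and a block of spectral radius less than $r$.

By Poincar\'e duality in $\tilde M$, we have $\rho(f^{-1})=\rho(f)$. Repeat the construction for $f^{-1}$ in $M\setminus N$, which $f^{-1}$ maps into itself. All the discs and homotopies involved have dimension at most 3, so they can be pushed off $N$, which is a neighborhood of a 2-complex. Hence $f^{-1}$ changes by left composition with diffeomorphisms supported away from $N$, and $f|_N$ does not change.
\end{proof}

\subsection{The middle handles}
Suppose $f$ has ends $N,N'$, and let $W=M\setminus\Int(N\cup N')$. The fundamental groups of $W$, $\partial N$ and $\partial N'$ all map isomorphically to $\pi$. So $W$ has a handle decomposition relative to $\partial N$ with indices in $[2,n-2]$ \cite{Milnor,Kervaire}. Let $W_k$ be the union of $N$ and the handles of $W$ of index at most $k$. Thus $W_1=N$ and $W_{n-2}=M\setminus\Int N'$, and $f$ maps each of these two sets into its interior.

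The handle chain complex of the pair $(\tilde W_{n-2},\tilde N)$ in $\tilde M$ is $\Lambda$-free. Let $t$ act on it by a chain map induced by a lift of $f$. This gives a complex $C(f)$ in degrees $[2,n-2]$, well defined up to equivalence once the lift is fixed.

\begin{proposition}\label{realize}
Suppose that $f$ has ends whose geometric matrices have spectral radius at most $r$, and that $C(f)$ is equivalent to a complex $C'$ of $r$-good lattices in degrees $[2,n-2]$. Then $f$ is isotopic to a Smale diffeomorphism with entropy at most $\log r$.
\end{proposition}

\begin{proof}
\emph{Step 1: the handle decomposition.} Fix good bases of $C'$ and an equivalence $u:C=C(f)\to C'$. A \emph{trivial pair} is a copy of $\Lambda\xrightarrow{1}\Lambda$ in degrees $k,k-1$, where $3\leq k\leq n-2$.

For each basis element $e$ of $C'$ of degree at least 3, add a trivial pair to $C$, and extend $u$ by sending its generators to $e$ and $\partial e$. The resulting map $C\oplus E\to C'$ is onto; in degree 2 this is because $u$ is onto on $H_2$. Its kernel $E'$ is an acyclic complex of stably free $\Lambda$-modules, hence contractible. We therefore get an isomorphism of $\Lambda$-complexes
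$$T:C\oplus E\longrightarrow C'\oplus E'$$
whose component $C\to C'$ is $u$. Add trivial pairs to both sides to make $E'$ free, and choose a basis for it. Let $T_k$ be the matrix of $T$ in degree $k$. For each $k$, add further trivial pairs meeting degree $k$ to both sides, and change their basis in degree $k$ on the right, so that the matrix of $T$ becomes $T_k\oplus T_k^{-1}\oplus I$. By Whitehead's lemma, this is a product of elementary matrices.

Trivial pairs are realized by creating cancelling handles, and elementary matrices by handle slides. So $W$ has a handle decomposition with based complex $C'\oplus E'$. No handles have been cancelled, which is why this works for $n=5$. Let $t$ act by zero on $E'$. Then $C'\oplus E'$ consists of $r$-good lattices in these bases, and the chain map induced by $f$ is chain homotopic to $t$.

\emph{Step 2: the chain map.} By general position, we can push the images of the cores off the handles of higher index and then shrink the handles. This isotopes $f$ to $g$ with $g(W_k)\subset\Int W_k$ for all $k$. Here and below we only compose on the left with isotopies supported in $\Int W_{n-2}\setminus g(N)$, so the ends are unaffected.

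A semilinear map of degree one is a sum of maps $s$ that send one basis element $e$ of degree $k$ to $\pm\gamma e'$, with $\gamma\in\pi$ and $e'$ a basis element of degree $k+1$, and send the other basis elements to zero. Given $s$, push a finger of the image of the core of $e$ along an arc in $\Int W_{k+1}$, so that it passes once across the cocore of $e'$ with the prescribed sign and group element. The arc exists because $g(W_k)$ has a spine of codimension at least 3. Then push the image back into $\Int W_k$ without crossing any cocore of index $k+1$. The chain homotopy given by this isotopy is $s$, so the induced chain map changes by $\partial s+s\partial$. After finitely many such moves, $g$ induces exactly $t$. Let $A_k$ be its matrix in degree $k$.

\emph{Step 3: the intersection points.} Fix $k\in[2,n-2]$. In $U=W_k\setminus\Int g(W_{k-1})$, let $P$ be the union of the images of the cores of the $k$-handles of $W$, and let $Q$ be the union of their cocores. We claim that $\pi_1(U\setminus(P\cup Q))\to\pi$ is an isomorphism.

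If $k\leq n-3$, then $W_k\setminus Q\simeq W_{k-1}$ has fundamental group $\pi$, and $g(W_{k-1})\cup P$ has a spine of codimension at least 3. If $k=n-2$, then $U\setminus P\simeq g(N')\setminus\Int N'$ has fundamental group $\pi$, and $Q$ has codimension $n-2\geq3$. This proves the claim.

Since $n\geq5$, the Whitney trick \cite[Theorem 6.6]{Milnor} now cancels any two intersection points of an image core and a cocore that have the same group element and opposite signs. The isotopy is supported in $\Int U$, so it does not affect the intersections in other degrees. We may therefore assume that the geometric matrix of the $k$-handles of $W$ is $|A_k|$, for every $k$.

\emph{Step 4: fitting.} In general position the 2-handles of $W$ miss those of $N$, and dually for $N'$. So the handles of $N$, those of $W$, and the duals of those of $N'$ form a handle decomposition of $M$, which $g$ respects after a small perturbation. Because $g(N)\subset N$ and $g^{-1}(N')\subset N'$, its geometric matrices are block triangular. The diagonal blocks are the $|A_k|$, the matrices of $N$, and the transposes of the matrices of $N'$. Apply Theorem \ref{fitting}.
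\end{proof}

\section{Proof of Theorem \ref{main}}

Fix $r>1$. We first show that a lattice with spectral radius less than $r$ has a two-term resolution by $r$-good lattices. We then apply this to $C(f)$.

\subsection{Rounding a Contraction}
Put $z=t^{-1}$, an element of the group $\pi\rtimes_\phi\Z$. Let $\mathcal A$ be the real Banach algebra of series
$$a=\sum_{j\geq0}z^ja_j,\qquad a_j\in\R\pi,\qquad \|a\|=\sum_jr^{-j}\|a_j\|_{\ell^1}<\infty.$$
Give $M_d(\mathcal A)$ the submultiplicative norm $\|B\|=\max_i\sum_k\|B_{ik}\|$. Call a matrix $G$ \emph{tame} if its entries are polynomials in $z$ with coefficients in $\Lambda$, if $G\equiv I$ modulo $z$, and if $\|G-I\|<1$.

\begin{lemma}\label{factor}
Let $A$ be the $d\times d$ matrix of a lattice $L$ with $\spr L<r$. Then there are tame matrices $G_1,\dots,G_m$ such that $G_m\cdots G_1(I-zA)$ is tame.
\end{lemma}

\begin{proof}
We have $\|(zA)^q\|=r^{-q}\max_i\|t^qe_i\|_{\ell^1}$, so $zA$ has spectral radius less than 1 in $M_d(\mathcal A)$. Hence $I-szA$ is invertible for all $s\in[0,1]$. Likewise, a tame matrix is invertible and stays invertible under the substitution $z\mapsto sz$.

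Choose $J$ with $d|\pi|\sum_{j\geq J}r^{-j}\leq\frac1{10}$. By rounding coefficients to the nearest integer and truncating, we see that:
\begin{quote}
$(*)$ Every $X\in M_d(\mathcal A)$ with $X\equiv I$ modulo $z^J$ is within $\frac1{10}$ of an integral polynomial matrix congruent to $I$ modulo $z^J$.
\end{quote}

Let $E_{ab}$ be the matrix units. For $j\geq1$ and $\gamma\in\pi$, the matrices $I\pm z^j\gamma E_{ab}$ are tame. Multiplying $I-zA$ on the left by finitely many of them, we can clear the coefficients of $z,z^2,\dots,z^{J-1}$ in turn. Call the resulting polynomial matrix $U$, and let $U_s$ be its image under $z\mapsto sz$. Then $U_s$ is a continuous path of invertible matrices, all congruent to $I$ modulo $z^J$, with $U_1=U$ and $U_0=I$. Choose $1=s_0>s_1>\dots>s_l=0$ such that
$$D_i=U_{s_i}U_{s_{i-1}}^{-1}\quad\text{satisfies}\quad\|D_i-I\|\leq\tfrac1{10}.$$

We construct tame matrices $F_i$ inductively, so that
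$$F_i\cdots F_1U=V_iU_{s_i},\qquad V_i\equiv I\bmod z^J,\qquad\|V_i-I\|\leq\tfrac15.$$
Start with $V_0=I$. Given $V_{i-1}$, put $X=D_iV_{i-1}^{-1}$. Then $\|X-I\|\leq\frac1{10}+\frac14+\frac1{40}=\frac38$. Let $F_i$ be the approximation to $X$ given by $(*)$. It is tame, since $\frac38+\frac1{10}<1$. Moreover,
$$V_i=F_iV_{i-1}D_i^{-1}=I+(F_i-X)V_{i-1}D_i^{-1},$$
so $\|V_i-I\|\leq\frac1{10}\cdot\frac65\cdot\frac{10}9<\frac15$. Thus the rounding errors do not accumulate. At the end, $F_l\cdots F_1U=V_l$ is an integral polynomial matrix within $\frac15$ of $I$, so it is tame.
\end{proof}

\subsection{Two-Term Resolutions}

\begin{proposition}\label{resolution}
If $L$ is a lattice with $\spr L<r$, there are exact sequences
$$0\to P'\to P\to L\to0,\qquad 0\to L\to Q\to Q'\to0$$
in which $P,P',Q,Q'$ are $r$-good lattices.
\end{proposition}

\begin{proof}
For a $d\times d$ matrix $S$ over $R$ that is monic of degree $\ell$ in $t$, let $[S]=R^d/R^dS$, using row vectors. This is a lattice with basis $t^ae_i$, $0\leq a<\ell$. For example, $L=[tI-A]$. If $S'$ is also monic, right multiplication by $S$ gives an exact sequence
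\begin{equation}\label{product}
0\to[S']\to[S'S]\to[S]\to0.
\end{equation}

If $G$ is tame of degree at most $\ell$ in $z$, then $[t^\ell G]$ is $r$-good. To see this, let $B$ be its matrix in the basis above, and let $w$ be the positive vector with entry $r^a$ at $t^ae_i$. The rows with $a<\ell-1$ satisfy $|B|w=rw$. The remaining rows satisfy $|B|w\leq rw$, because $\|G-I\|<1$. Hence $\spr|B|\leq r$.

Now let $G=G_m\cdots G_1(I-zA)$ be as in Lemma \ref{factor}, and let $\ell_i$ be the degree of $G_i$. Conjugation by $t$ preserves tameness. So with $\ell=1+\sum\ell_i$ we can write
$$t^\ell G=S_m\cdots S_1(tI-A),$$
where each $S_i$ is $t^{\ell_i}$ times a tame matrix. By \eqref{product}, $P'=[S_m\cdots S_1]$ is an iterated extension of $r$-good lattices, so it is $r$-good. Take $P=[t^\ell G]$ and apply \eqref{product} again to get the first sequence. For the second, apply the first to the dual of $L$ and dualize.
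\end{proof}

\subsection{Complexes}
The following lemma moves all the difficulty in a complex into its top degree. Replacing a lattice by a presentation is also the basic move in \cite[Lemma 3.3]{WW}.

\begin{lemma}\label{complexes}
Let $\mathcal C$ be a class of modules that is closed under submodules, quotients and extensions, and contains the lattices with $t=0$. Suppose that every module in $\mathcal C$ is a quotient of an $r$-good lattice in $\mathcal C$. Let $C$ be a complex in degrees $[a,b]$, $a<b$, with homology in $\mathcal C$.
\begin{enumerate}
\item $C$ is equivalent to a complex $C'$ in degrees $[a,b]$ whose terms all lie in $\mathcal C$, with $C'_k$ $r$-good for $k<b$.
\item If $C'_b$ embeds in an $r$-good lattice with $r$-good quotient, then $C$ is equivalent to a complex of $r$-good lattices in degrees $[a,b]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $a\leq k<b$, and suppose that the terms of degree less than $k$ are $r$-good and lie in $\mathcal C$. The module $H=\coker\partial_{k+1}$ is an extension of a submodule of $C_{k-1}$ by $H_k(C)$, so it lies in $\mathcal C$. Choose a surjection $P\to H$ with $P\in\mathcal C$ an $r$-good lattice, and lift it to a $\Lambda$-linear map $j:P\to C_k$. Then $jt-tj=\partial s$ for some semilinear $s:P\to C_{k+1}$. Define
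$$C'_k=P,\qquad C'_{k+1}=\{(x,c)\in P\oplus C_{k+1}:jx=\partial c\},\qquad t(x,c)=(tx,\,tc+sx),$$
and keep the other terms. The new differentials, from degrees $k+2$, $k+1$ and $k$, are $c\mapsto(0,\partial c)$, $(x,c)\mapsto x$ and $x\mapsto\partial jx$. They are $R$-linear.

The sequence $0\to C'_{k+1}\to P\oplus C_{k+1}\to C_k\to0$ of $\Lambda$-modules is exact. So $C'_{k+1}\oplus C_k$ is free. We can make $C'_{k+1}$ itself free by adding to $P$ a copy of $C_k$ on which $t$, $j$ and $s$ vanish. Exactness also shows that $j$ and $(x,c)\mapsto c$ define a quasi-isomorphism $C'\to C$. It commutes with $t$ up to the homotopy $s$, so it is an equivalence.

Carry this out for $k=a,\dots,b-1$. The final top term is an extension of a submodule of $C'_{b-1}$ by $H_b(C)$, so it lies in $\mathcal C$.

(2) Given $0\to C'_b\to Q\to Q'\to0$, replace $C'_b$ by $Q$, and replace $C'_{b-1}$ by the pushout $(C'_{b-1}\oplus Q)/C'_b$. The pushout is an extension of $Q'$ by $C'_{b-1}$, so it is $r$-good. The inclusion of $C'$ in the new complex is $R$-linear, and its cokernel $Q'\to Q'$ is acyclic.
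\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $r>\rho(f)\geq1$. After an isotopy, $f$ has ends whose geometric matrices have spectral radius less than $r$: use two balls if $M$ is simply connected, and Lemma \ref{ends} otherwise. The modules $H_*(\tilde N)$ and $H_*(\tilde M,\tilde W_{n-2})$ are computed by handle complexes whose matrices of norms are bounded entrywise by these geometric matrices or their transposes. So they have spectral radius less than $r$, as does $H_*(\tilde M)$. By the long exact sequences for $\tilde N\subset\tilde W_{n-2}\subset\tilde M$, the same holds for the homology of $C(f)$.

Let $\mathcal C$ be the class of modules with spectral radius less than $r$. It satisfies the hypotheses of Lemma \ref{complexes} by Lemma \ref{cyclic}, and Proposition \ref{resolution} supplies the embedding in part (2). So $C(f)$ is equivalent to a complex of $r$-good lattices in degrees $[2,n-2]$. By Proposition \ref{realize}, $f$ is isotopic to a Smale diffeomorphism with entropy at most $\log r$. The formula for the infimum follows from \eqref{yomdin}.
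\end{proof}

\section{Proof of Theorem \ref{exact}}

In this section $R=\Z[t]$, $\rho=\rho(f)>1$, and \emph{good} means $\rho$-good. A module is \emph{small} if its spectral radius is less than $\rho$. It is \emph{admissible} if each of its eigenvalues either has modulus less than $\rho$ or is $\rho$ times a root of unity. For a module $H$, let $\nu_H(\zeta)$ be the multiplicity of the eigenvalue $\rho\zeta$, where $|\zeta|=1$. The function $\nu_H$ is additive in exact sequences.

\subsection{The Spectrum of a Good Lattice}
We may assume that some power of $\rho$ is Perron. Under (3), take a power that kills the phases of all the eigenvalues of modulus $\rho$. Under (2), a Markov partition exhibits $\rho$ as the spectral radius of an irreducible nonnegative integer matrix, and we take the power to be its period.

It follows that all conjugates of $\rho$ have modulus at most $\rho$. So $\rho^q$ is Perron exactly when $(\rho')^q=\rho^q$ for each conjugate $\rho'$ of modulus $\rho$. This holds exactly when $p\mid q$.

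Let $\mathbf 1_q$ be the indicator function of the set of $q$th roots of unity. Let $\mathcal B$ be the group of finitely supported integer-valued functions on the roots of unity whose value at $\zeta$ depends only on the order of $\zeta^p$. By M\"obius inversion, $\mathcal B$ is generated by the $\mathbf 1_q$ with $p\mid q$. Condition (3) says that $H_*(M)$ is admissible and $\nu_f\in\mathcal B$.

\begin{lemma}\label{blocks}
Every good lattice $P$ is admissible and has $\nu_P\in\mathcal B$. For each multiple $q$ of $p$, there is a good lattice $L_q$ with $\nu_{L_q}=\mathbf 1_q$.
\end{lemma}

\begin{proof}
Let $B$ be a matrix of $P$ with $\spr|B|\leq\rho$. Passing to diagonal blocks, we may assume that $|B|$ is irreducible and that $B$ has an eigenvalue $\rho e^{i\theta}$. By Wielandt's lemma \cite[Chapter XIII, \S2]{Gantmacher}, $\spr|B|=\rho$ and $B$ is conjugate to $e^{i\theta}|B|$. Let $q$ be the period of $|B|$. By Perron--Frobenius, $\rho^q$ is Perron, so $p\mid q$, and $\nu_P$ is the indicator function of a coset of the group of $q$th roots of unity. Since $B$ is real, this coset is invariant under complex conjugation. So $\nu_P$ is $\mathbf 1_q$ or $\mathbf 1_{2q}-\mathbf 1_q$.

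Lind proved that every Perron number is the spectral radius of a primitive nonnegative integer matrix \cite{Lind}. Let $D$ be such a matrix for $\rho^q$. Define $L_q$ by the $q$-block cyclic matrix with blocks $I,\dots,I,D$. It is nonnegative, with characteristic polynomial $\det(t^qI-D)$.
\end{proof}

\subsection{Achieving the Bound}
Call a module $H$ \emph{resolvable} if there is an exact sequence $0\to P'\to P\to H\to0$ with $P$ and $P'$ good lattices.

\begin{lemma}\label{closure}
The following modules are resolvable:
\begin{enumerate}
\item[(a)] an extension of one resolvable module by another;
\item[(b)] the quotient of a resolvable module by a good sublattice;
\item[(c)] the quotient of a good lattice by a small submodule;
\item[(d)] any small module.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $0\to H_1\to H\to H_2\to0$ be exact, and let $\alpha_i:P_i\to H_i$ be surjections from good lattices with good kernels. Lift $\alpha_2$ to an additive map $j:P_2\to H$. Then $tj-jt=\alpha_1s$ for some additive $s:P_2\to P_1$. Let $t$ act on $P_1\oplus P_2$ by $t(x,y)=(tx+sy,ty)$. This lattice is good, and $(x,y)\mapsto\alpha_1x+jy$ is an $R$-linear surjection onto $H$. Its kernel is an extension of $\ker\alpha_2$ by $\ker\alpha_1$, so it is good.

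(b) If $0\to P'\to P\to H\to0$ is a resolution and $K\subset H$ is good, then the kernel of $P\to H/K$ is an extension of $K$ by $P'$.

(c) Let $K\subset P$ be small. Proposition \ref{resolution}, with $r=\rho$, gives $0\to K\to Q\to Q'\to0$ with $Q,Q'$ good. The pushout $(P\oplus Q)/K$ is an extension of $Q'$ by $P$, so it is good. It contains $Q$, with quotient $P/K$.

(d) By Lemma \ref{cyclic}, a small module is a quotient of a lattice that is both good and small. Apply (c).
\end{proof}

\begin{proposition}\label{criterion}
An admissible module $H$ with $\nu_H\in\mathcal B$ is resolvable. Every admissible module is a quotient of a good lattice.
\end{proposition}

\begin{proof}
By Lemma \ref{closure}(b), we may add copies of the lattices $L_q$ to $H$. So we may assume that $\nu_H=\mathbf 1_{q_1}+\dots+\mathbf 1_{q_m}$, with each $q_i$ a multiple of $p$. We use induction on $m$. If $m=0$, then $H$ is small.

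Otherwise, put $L=L_{q_1}$. Its eigenvalues of modulus $\rho$ are simple. Hence $L\otimes\Q$ is the direct sum of a part with only smaller eigenvalues and of modules $\Q[t]/(\chi_i)$, for distinct irreducible polynomials $\chi_i$ that each have a root of modulus $\rho$. As $\nu_H\geq\mathbf 1_{q_1}$, each $\chi_i$ divides the characteristic polynomial of $H$. So there is a $\Q[t]$-linear map $L\otimes\Q\to H\otimes\Q$ that is injective on $\bigoplus\Q[t]/(\chi_i)$. An integer multiple of it comes from an $R$-linear map $L\to H$, whose kernel is small. The image $I$ is resolvable by Lemma \ref{closure}(c), and $\nu_{H/I}=\nu_H-\mathbf 1_{q_1}$. So $H/I$ is resolvable by induction, and $H$ is resolvable by Lemma \ref{closure}(a).

Now let $H$ be any admissible module. It is annihilated by a monic integer polynomial whose roots are eigenvalues of $H$, roots of unity, or zero. For sufficiently divisible $q$, this polynomial divides $\chi^e\psi$ for some $e$, where $\chi$ is the characteristic polynomial of $L_q$ and $\psi$ is a monic integer polynomial with all roots of modulus less than $\rho$. So $H$ is a quotient of a sum of copies of $\Z[t]/(\chi^e\psi)$, which is resolvable by the first part.
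\end{proof}

\begin{proof}[Proof that (3) implies (1)]
Take two balls as ends, so that $C(f)$ has homology $H_k(M)$ in degrees $2\leq k\leq n-2$. By Lemma \ref{blocks} and Proposition \ref{criterion}, we can apply Lemma \ref{complexes} with $r=\rho$ and with $\mathcal C$ the class of admissible modules. Let $C'$ be the complex given by part (1) of that lemma. By additivity,
$$\sum_k(-1)^k\nu_{C'_k}=\nu_f\in\mathcal B.$$
The terms with $k<n-2$ lie in $\mathcal B$ by Lemma \ref{blocks}, so the top term does too. Hence the dual of $C'_{n-2}$ is resolvable, and dualizing gives the embedding needed for part (2). Proposition \ref{realize} now gives a Smale diffeomorphism isotopic to $f$ with entropy at most $\log\rho$. Equality holds by \eqref{yomdin}.
\end{proof}

\subsection{The Obstruction}
Let $g$ be as in (2). We use the standard theory of Axiom A diffeomorphisms \cite{Bowen,Franks}. There is a filtration of $M$ by compact codimension-zero submanifolds $X_i$, with $g(X_i)\subset\Int X_i$, such that the maximal invariant subset of the closure $Y$ of $X_i\setminus X_{i-1}$ is a basic set $\Omega$. Fix $i$. Let $u$ be the rank of the unstable bundle $E^u$ over $\Omega$, and let $h=\htop(g|_\Omega)\leq\log\rho$. The following estimate uses the method of Shub and Williams \cite{SW}.

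\begin{lemma}\label{strict}
For $k\neq u$, the spectral radius of $g$ on $H_k(X_i,X_{i-1};\R)$ is less than $e^h$.
\end{lemma}

\begin{proof}
Represent a relative cohomology class by a closed $k$-form $\alpha$ on $X_i$ vanishing on $X_{i-1}$. By Lefschetz duality, such classes are detected by integrating against closed $(n-k)$-forms $\beta$ on $Y$ vanishing near $\partial X_i$. On $Y$, the form $(g^m)^*\alpha$ is supported in $Y_m=\bigcap_{j=0}^mg^{-j}(Y)$. So
$$\Big|\int_Y(g^m)^*\alpha\wedge\beta\Big|\leq C\int_{Y_m}\|\textstyle\bigwedge^kDg^m\|.$$

Choose a continuous metric adapted to $\Omega$ in which the stable and unstable bundles are orthogonal. Let $J(y)$ be the Jacobian of $Dg$ on $E^u_y$. Since $k\neq u$, there are $\theta<1$ and $\delta>0$ such that $\|\bigwedge^kDg(x)\|\leq\theta J(y)$ whenever $y\in\Omega$ and $d(x,y)\leq\delta$. We may take $\delta$ as small as we like.

There is $m_0$ such that, for $x\in Y_m$, the orbit segment from $g^{m_0}x$ to $g^{m-m_0}x$ is $\delta/2$-shadowed by an orbit in $\Omega$. So $g^{m_0}(Y_m)$ is covered by $e^{m(h+o(1))}$ Bowen balls of radius $\delta$ and length $m'=m-2m_0$, with centers $y\in\Omega$. Put $J_{m'}(y)=\prod_{j<m'}J(g^jy)$. The ball with center $y$ has volume at most $C/J_{m'}(y)$ by the volume lemma \cite[Lemma 4.7]{Bowen}, and on it $\|\bigwedge^kDg^{m'}\|\leq\theta^{m'}J_{m'}(y)$. The integral is therefore at most $\theta^me^{m(h+o(1))}$.
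\end{proof}

\begin{proof}[Proof that (2) implies (3)]
Choose a fine Markov partition of $\Omega$, and orient $E^u$ over each rectangle. Let $B$ be the transition matrix, with signs recording whether $Dg$ preserves these orientations. Then $|B|$ is irreducible with spectral radius $e^h\leq\rho$, so $B$ defines a good lattice.

The index of a fixed point $x\in\Omega$ of $g^m$ is $(-1)^u$ times the sign of $\det(Dg^m|E^u_x)$. The symbolic coding is bijective over orbits that avoid the boundary of the partition. The remaining periodic orbits lie entirely in the stable boundary or entirely in the unstable boundary, hence in a proper closed invariant subset of $\Omega$. Its preimage is a proper subshift of an irreducible subshift of finite type, so it has entropy less than $\log\rho$. Thus, for some $\rho'<\rho$, the Lefschetz formula gives
$$\sum_k(-1)^k\tr\big(g^m\,|\,H_k(X_i,X_{i-1};\R)\big)=(-1)^u\tr B^m+O\big((\rho')^m\big).$$
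By Lemma \ref{strict}, after increasing $\rho'$ if necessary, the terms with $k\neq u$ can be absorbed in the error. So the eigenvalues of modulus at least $\rho$ on $H_u(X_i,X_{i-1})$ are those of $B$, with the same multiplicities.

By Lemmas \ref{blocks} and \ref{strict}, each $H_k(X_i,X_{i-1})$ is therefore admissible, with multiplicity function in $\mathcal B$. The long exact sequences of the filtration show that $H_*(M)$ is admissible, and that $\nu_f$ is the alternating sum of these functions. Hence $\nu_f\in\mathcal B$.
\end{proof}

\section{Dynamics on $G_2$-Manifolds}

The second half of condition (3) disappears on passing to a suitable power of $f$, so it cannot be detected by working with iterates. It is nevertheless a real restriction, even on $G_2$-manifolds.

\begin{proposition}
There is a closed simply connected irreducible $G_2$-manifold with a mapping class that contains no structurally stable entropy minimizer, although its tenth power contains one.
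\end{proposition}

\begin{proof}
Many twisted connected sums are 2-connected, with torsion-free $H^4$ and $b^3\geq5$ \cite{CHNP}. By Wilkens' classification \cite{Wilkens}, such a manifold $M$ splits off $b^3-1$ connected summands $S^3\times S^4$. Now $\#_4(S^3\times S^4)$ bounds a union of one 0-handle and four 3-handles. Sliding these handles realizes every element of $SL(4,\Z)$ on $H_3$ by an orientation-preserving diffeomorphism. After an isotopy it fixes a disc, so it extends by the identity over the rest of $M$.

Let $\tau$ be the golden ratio and $\zeta=e^{2\pi i/5}$. Let $f$ realize multiplication by the unit $\tau\zeta$ on $\Z[\zeta]\cong\Z^4$. Apart from 1, its eigenvalues on $H_3(M)$ are $\tau\zeta^{\pm1}$ and $-\tau^{-1}\zeta^{\pm2}$, and its eigenvalues on $H_4(M)$ are their inverses. So $\rho(f)=\tau$ and $p=1$. We have $\nu_f(\zeta)=-1$ and $\nu_f(\zeta^2)=0$, although $\zeta$ and $\zeta^2$ have the same order.

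By Theorem \ref{exact}, every structurally stable diffeomorphism in the class of $f$ has entropy greater than $\log\tau$. By Theorem \ref{main}, the infimum is $\log\tau$. On the other hand, the eigenvalues of $f^{10}$ of largest modulus all equal $\tau^{10}$, so Corollary \ref{G2} applies to $f^{10}$.
\end{proof}

We end with three questions that our methods do not settle. The first is an analog of a question of Farb and Looijenga \cite[Question 1.4]{FL}.

\begin{question}[Non-Hyperbolic Minimizers]
Does every mapping class of a closed irreducible $G_2$-manifold contain a diffeomorphism with entropy exactly $\log\rho(f)$?
\end{question}

\begin{question}[Dimension Four]
Does Theorem \ref{main} hold for closed simply connected 4-manifolds? The algebra of Section 3 has no dimension restriction, but Proposition \ref{realize} uses the Whitney trick and handles of two different middle indices.
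\end{question}

\begin{question}[Infinite Fundamental Groups]
Does Lemma \ref{factor} hold over the group ring of an infinite group, with $\spr L$ replaced by the growth rate of the $\ell^1$-norm? The rounding statement $(*)$ is where our proof of it uses finiteness.
\end{question}

\end{document}
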